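\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Isom}{Isom}

\title{Positive Einstein metrics without symmetry or special holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small
The standard constructions of closed Einstein manifolds with positive scalar curvature impose a continuous symmetry or a reduction of the holonomy. We show that neither is necessary: in every sufficiently large dimension $d$ there is a closed simply connected Einstein manifold with positive scalar curvature, holonomy $SO(d)$ and trivial isometry group. More generally, every finite group occurs as the full isometry group, and the same holds for non-Einstein shrinking Ricci solitons. The metrics are multiply warped products over a sphere. As the dimensions of the fibers tend to infinity, their equations converge to a variational problem that is invariant under an involution. An explicit branch of solutions leaves the fixed-point set where the normal Morse index jumps. These solutions are degenerate, but they form a homologically visible critical set, which survives for fibers of finite dimension.
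\end{abstract}

\section{Introduction}

A Riemannian metric $\hat g$ on a closed manifold $M$ is a \emph{gradient shrinking Ricci soliton} if
\begin{equation}\label{soliton}
\Ric_{\hat g}+\nabla^2F=\lambda\hat g
\end{equation}
for a function $F$ and a constant $\lambda>0$. When $F$ is constant, we call $\hat g$ a \emph{positive Einstein metric}. There is no general existence theory for \eqref{soliton}, and the known solutions come from two sources; see \cite{Besse,Wang,Cao}.

The first source is symmetry. It gives the homogeneous metrics, the torus bundles of Wang and Ziller \cite{WZ}, and the cohomogeneity one metrics of B\"ohm \cite{Bohm} and of Foscolo and Haskins \cite{FH}. The second is special holonomy, which gives for instance Tian's K\"ahler--Einstein metrics on cubic surfaces \cite{Tian}. These have no Killing fields. Sasaki--Einstein metrics \cite{BGK} and the Chen--LeBrun--Weber metric \cite{CLW} are derived from K\"ahler geometry and have generic holonomy, but they carry a Killing field by construction. This leaves a basic question.

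\begin{quote}
\emph{Is there a closed simply connected positive Einstein manifold with generic holonomy and without continuous symmetries?}
\end{quote}

To our knowledge, no example has appeared in any dimension. For negative Einstein constant and infinite fundamental group, examples are provided by hyperbolic manifolds and by the gluing constructions in \cite{Anderson,FP}. Belolipetsky and Lubotzky \cite{BL} even realized every finite group as the isometry group of a closed hyperbolic manifold.

The same question arises for non-Einstein solitons. A K\"ahler soliton has the Killing field $J\nabla F$. Buttsworth and Wood \cite{BW} recently answered a question of Tian and Cao by constructing an irreducible compact soliton that is neither Einstein nor K\"ahler. Their example has cohomogeneity one under $SU(3)\times S^1$.

In this work we answer both questions, using multiply warped products over $S^n$. Our construction has features in common with the scheme by which Asselle, Kormann and Testolina \cite{AKT} obtain non-planar balanced configurations of the $n$-body problem. They consider functionals that are invariant under an involution, with a parameter that has no effect on the fixed-point set. A jump of the Morse index in the normal directions forces critical points to leave this set. Degeneracy that remains after dividing out the symmetries is harmless, provided that the critical point is homologically visible, that is, has non-trivial local homology.

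In our problem this structure appears when the dimensions of the fibers tend to infinity. The involution changes the sign of the logarithms of the warping functions, and its fixed points correspond to Riemannian products. The criterion in \cite{AKT} is local, whereas we need solutions at a prescribed value of the parameter. We therefore write down the bifurcating branch instead of quoting the criterion, and we use a classical reduction to return to fibers of finite dimension. This gives the following.

\begin{thm}\label{thm_1}
Let $n\ge3$, $K\ge1$ and $r\in\{n+1,n+2\}$. There is $m_0$ with the following property. Let $N_1,\dots,N_r$ be closed simply connected positive Einstein manifolds whose dimensions satisfy $m_0\le m_i\le Km_j$ for all $i,j$. Then
\[
M=S^n\times N_1\times\dots\times N_r
\]
carries a solution of \eqref{soliton} with holonomy $SO(\dim M)$, whose only Killing fields are the sums of Killing fields of the $N_i$. It is Einstein if $r=n+2$, and it is not Einstein if $r=n+1$.
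\end{thm}

The closest earlier metrics are those of B\"ohm \cite{Bohm} on products of a low-dimensional sphere with an Einstein manifold. They are rotationally symmetric on the sphere, whereas in Theorem~\ref{thm_1} no continuous symmetry of the sphere survives. Letting the dimension of a fiber tend to infinity is a known device; see \cite[\S6]{Perelman} and \cite{Case}. Our limit functional is the entropy of the Ricci flow coupled with the harmonic map flow \cite{Muller}, with an additional quadratic potential. Its explicit critical points are of the type used in \cite{GZ}. For non-compact Einstein metrics, a symmetry-breaking bifurcation was recently found by Delay \cite{Delay}.

Taking products of cubic surfaces as fibers in Theorem~\ref{thm_1} already answers the two questions. A finer study of the degenerate critical set allows us to prescribe the isometry group.

\begin{thm}\label{thm_2}
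Let $\Gamma$ be a finite group, possibly trivial. In every sufficiently large dimension $d$ there exist
\begin{itemize}
\item[(a)] a positive Einstein manifold, and
\item[(b)] a non-Einstein gradient shrinking Ricci soliton,
\end{itemize}
which are closed and simply connected, have holonomy $SO(d)$, and have full isometry group isomorphic to $\Gamma$.
\end{thm}

Visibility also applies where we have no information on non-degeneracy, as in the next result.

\begin{thm}\label{thm_3}
Every finite group that acts freely and orthogonally on a sphere is the fundamental group of a closed positive Einstein manifold with no non-zero local Killing field.
\end{thm}

The dimension thresholds come from the implicit function theorem, and we do not estimate them. We make no claim about low dimensions.

In Section~2 we reduce \eqref{soliton} to a variational problem on the sphere and describe the isometries and the holonomy of its solutions. Section~3 treats the limit problem. Section~4 contains the abstract perturbation theorem, which we apply in Section~5 to prove Theorems~\ref{thm_1} and~\ref{thm_3}. Theorem~\ref{thm_2} is proved in Section~6.

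\section{Multiply warped products: definition and main properties}

Throughout, $n\ge3$ and
\[
\lambda=\frac n2,\qquad \theta=\frac{n-2}2 .
\]
We denote by $g_0$ the metric of the unit sphere $S^n\subset\R^{n+1}$. Integrals without an indicated measure are averages over $(S^n,g_0)$. We write $\Delta=\tr\nabla^2$ and $\Delta_fu=\Delta u-\langle df,du\rangle$.

Let $(N_i,g_i)$, $i=1,\dots,r$, be closed and simply connected, of dimension $m_i$, with $\Ric_{g_i}=\lambda g_i$. Set
\[
N=N_1\times\dots\times N_r,\qquad m=\sum_im_i,\qquad w_i=\frac{m_i}m,\qquad \eps=m^{-1/2}.
\]
We equip $\R^r$ with the scalar product $\sum_iw_ia_ib_i$, and we write $\one=(1,\dots,1)$ and $\bar a=\sum_iw_ia_i$. Consider triples $z=(g,f,\phi)$, where $g$ is a metric on $S^n$, $f:S^n\to\R$ and $\phi:S^n\to\R^r$. Each triple defines a metric and a function on $M=S^n\times N$ by
\begin{equation}\label{ansatz}
\hat g=g+\sum_ie^{2\eps\phi_i}g_i,\qquad F=f+\eps^{-1}\bar\phi .
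\end{equation}
We introduce the potential
\begin{equation}\label{potential}
V_\eps(\phi)=\frac\lambda{\eps^2}\sum_iw_i\big(e^{-2\eps\phi_i}-1+2\eps\phi_i\big)
=\sum_iw_i\Big(n\phi_i^2-\frac{2n}3\eps\phi_i^3+\frac n3\eps^2\phi_i^4+\dots\Big)
\end{equation}
and the system
\begin{equation}\label{system}
\begin{aligned}
\E_1&:=\Ric_g+\nabla^2f-\textstyle\sum_iw_i\,d\phi_i\otimes d\phi_i-\lambda g=0,\\
(\E_2)_i&:=\Delta_f\phi_i+\lambda\eps^{-1}\big(1-e^{-2\eps\phi_i}\big)=0,\\
\E_3&:=\Delta_ff+nf+V_\eps(\phi)=0 .
\end{aligned}
\end{equation}

\begin{prop}\label{prop:reduction}
If $z$ solves \eqref{system}, then $(\hat g,F)$ solves \eqref{soliton}.
\end{prop}

\begin{proof}
Put $u_i=\eps\phi_i$, so that $F=f+\sum m_iu_i$. We use the warped product formulas \cite[Ch.~9.J]{Besse}. Both $\Ric_{\hat g}$ and the Hessian of $F$ are block diagonal. On $TS^n$ they equal
\[
\Ric_g-\sum_im_i(\nabla^2u_i+du_i\otimes du_i)\qquad\text{and}\qquad\nabla^2F,
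\]
and their sum is $\lambda g+\E_1$. On $TN_i$ they equal $\hat g$ multiplied by
\[
\lambda e^{-2u_i}-\Delta u_i-\sum_jm_j\langle du_i,du_j\rangle\qquad\text{and}\qquad\langle du_i,dF\rangle,
\]
and these factors add up to $\lambda-\eps(\E_2)_i$.
\end{proof}

System \eqref{system} makes sense for all positive weights $w$ of sum one. It depends smoothly on $w$ and on $\eps\in\R$, including $\eps=0$. Define
\[
\W_\eps(z)=\int\big(R_g+|df|^2-|d\phi|^2+nf+V_\eps(\phi)-n\theta\big)\,d\mu,
\qquad d\mu=\frac{e^{-f-\theta}\,dv_g}{\operatorname{vol}(g_0)} .
\]
For a variation $\dot z=(h,\eta,\psi)$, the measure $d\mu$ varies by $\sigma\,d\mu$, where $\sigma=\frac12\tr h-\eta$. Perelman's formula \cite[\S1.1]{Perelman} says that the variation of $\int(R_g+|df|^2)\,d\mu$ is
\[
\int\big(-\langle\Ric_g+\nabla^2f,h\rangle+\sigma(R_g+2\Delta f-|df|^2)\big)\,d\mu .
\]
Adding the remaining terms, we obtain
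\begin{equation}\label{variation}
d\W_\eps(z)\dot z=\int\big(-\langle\E_1,h\rangle+\sigma(\tr\E_1+\E_3)+2\langle\E_2,\psi\rangle\big)\,d\mu .
\end{equation}
Thus the solutions of \eqref{system} are the critical points of $\W_\eps$. Einstein metrics correspond to the subspace $F=0$, which decouples from the remaining directions.

\begin{prop}\label{prop:decoupling}
Every critical point of the restriction of $\W_\eps$ to $\{\bar\phi+\eps f=0\}$ solves \eqref{system}.
\end{prop}

\begin{proof}
We have $\bar\E_2+\eps\E_3=(\Delta_f+n)(\bar\phi+\eps f)=0$. Put $\E_0=\tr\E_1+\E_3$. The variations $(h,0,0)$ give $\E_1=\frac12\E_0g$. The variations $(0,\eta,-\eps\eta\one)$ give $\E_0=-2\eps\bar\E_2=2\eps^2\E_3$. Inserting both in the definition of $\E_0$ yields $(1+(n-2)\eps^2)\E_3=0$. Hence $\E_3$, $\E_1$ and $\bar\E_2$ vanish. Finally, the variations $(0,0,\psi)$ with $\bar\psi=0$ give $\E_2=0$.
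\end{proof}

We shall treat two cases at once. In each, $\phi$ takes values in a subspace $E\subset\R^r$ and we study a functional $\F_\eps$:
\begin{itemize}
\item in the \emph{soliton case}, $E=\R^r$ and $\F_\eps=\W_\eps$;
\item in the \emph{Einstein case}, $E=\one^\perp$ and $\F_\eps(g,f,\phi)=\W_\eps(g,f,\phi-\eps f\one)$.
\end{itemize}
Both functionals are invariant under diffeomorphisms of $S^n$. In the Einstein case, \eqref{potential} gives
\begin{equation}\label{comparison}
\F_\eps(z)=\W_\eps(z)+\eps^2\int\big(nf^2+2nf|\phi|^2-|df|^2\big)\,d\mu+O(\eps^3).
\end{equation}

Let $G_w$ be the group of pairs $(R,\pi)$, where $R\in O(n+1)$ and $\pi$ is a permutation of the indices that preserves $w$. It acts on triples by pushing forward with $R$ and permuting the components of $\phi$, and it preserves $\F_\eps$. If $(R,\pi)$ fixes $z$ and $N_{\pi(i)}=N_i$ for all $i$, then $(R,\pi)$ acts on $M$ as an isometry of $\hat g$. The next result is a converse.

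\begin{prop}\label{prop:isometries}
Let $z$ solve \eqref{system}. Assume that $\phi:S^n\to\R^r$ is injective and that the $\phi_i$ are pairwise distinct. Let $\Psi$ be an isometry of $\hat g$, and suppose that one of the following holds: $\Psi$ is isotopic to the identity, or $b_n(N)=0$, or all $N_i$ are K\"ahler.

Then $\Psi$ is the product of an isometry $\Psi_0$ of $g$ and of isometries $N_i\to N_{\pi(i)}$, for a permutation $\pi$ with $\phi_{\pi(i)}\circ\Psi_0=\phi_i$. If $\pi$ is the identity, so is $\Psi_0$.
\end{prop}

\begin{rmk}\label{rmk:killing}
It follows that the Killing fields of $\hat g$ are the sums of Killing fields of the $N_i$. For this conclusion the $\phi_i$ need not be distinct. Indeed, fibers with the same warping function can be merged, and a Killing field of a closed Riemannian product is a sum of Killing fields of the factors.
\end{rmk}

\begin{proof}
Put $u_i=\eps\phi_i$. The $n$-form $e^{-\sum m_iu_i}dv_g$ on $M$ is closed, and its Hodge dual is, up to sign, the volume form of $\sum g_i$. It is therefore harmonic, and its kernel is $TN$. In the first two cases $\Psi$ preserves this form up to sign, so $\Psi$ preserves $TN$.

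In the third case we use $2$-forms. The pullback of a harmonic $2$-form on $N_i$ is harmonic on $M$, because its Hodge dual is the product of a top-degree form on $S^n$ and a closed form on $N$. These pullbacks span $H^2(M;\R)$, since $n\ge3$ and $b_1(N_i)=0$. They include the K\"ahler forms. So the common kernel of all harmonic $2$-forms is $TS^n$, and $\Psi$ preserves it.

In all cases $\Psi$ preserves the two orthogonal distributions $TS^n$ and $TN$. Hence $\Psi=\Psi_0\times\Psi_N$, and $\Psi_N^*g_{\Psi_0(x)}=g_x$ for the metrics $g_x=\sum e^{2u_i(x)}g_i$. Let $\Pi_i$ be the projection onto $TN_i$. Differentiating in $x$, we see that $d\Psi_N$ conjugates $\sum du_i(X)\Pi_i$ to $\sum du_i(d\Psi_0X)\Pi_i$ for every $X\in TS^n$.

The forms $du_i$ are pairwise distinct, because $du_i=du_j$ and $\E_2=0$ imply $u_i=u_j$. The joint eigenspaces of these endomorphisms are therefore the $TN_i$. Thus $d\Psi_N(TN_i)=TN_{\pi(i)}$, where $\pi$ is determined by $\Psi_0^*du_{\pi(i)}=du_i$. Consequently $\Psi_N$ is a product of homotheties $N_i\to N_{\pi(i)}$. They are isometries, since all the Einstein constants equal $\lambda$, and so $u_{\pi(i)}\circ\Psi_0=u_i$. The last claim follows from the injectivity of $\phi$.
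\end{proof}

\begin{prop}\label{prop:holonomy}
If all the Hessians $\nabla^2e^{\eps\phi_i}$ are non-degenerate at some point of $S^n$, then $\hat g$ has holonomy $SO(\dim M)$.
\end{prop}

\begin{proof}
Let $H_i=e^{-\eps\phi_i}\nabla^2e^{\eps\phi_i}$. For $X\in TS^n$ and $Y\in TN_i$, the curvature operator of $\hat g$ maps $X\wedge Y$ to $-H_iX\wedge Y$. The holonomy algebra contains the image of the curvature operator. Over the given point it therefore contains $TS^n\wedge TN$, which generates $\mathfrak{so}(TM)$. Since $M$ is simply connected, the claim follows.
\end{proof}

\section{Normal Morse index and critical points of the limit problem}

Assume from now on that $\dim E\ge n+1$. For $s>0$, let $\F^s$ be obtained from $\F_0$ by replacing $V_0=n|\phi|^2$ with $s\lambda|\phi|^2$. The value $s=2$ gives back $\F_0$.

Each $\F^s$ is invariant under the involution $\phi\mapsto-\phi$, and its restriction to the fixed-point set $\{\phi=0\}$ does not depend on $s$. The triple $\big(\frac{n-1}\lambda g_0,0,0\big)$ is a constant branch of critical points. Along it, the normal Hessian of $-\F^s$ is a positive multiple of $-\Delta-s\lambda$. Its Morse index jumps by $(n+1)\dim E$ at
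\[
s_*=\frac n{n-1},
\]
and $s_*<2$ precisely because $n\ge3$. This is the situation of \cite[Theorem~1.1]{AKT}.

A bifurcating branch can be given explicitly. For $s\ge s_*$ set $\theta_s=n-1-n/s$, and choose $p_1,\dots,p_r\in\R^{n+1}$ with $\sum w_i\,p_i\otimes p_i=\theta_sI$. In the Einstein case require also $\sum w_ip_i=0$. Then
\[
g=\frac2s\,g_0,\qquad f=-\frac s2\,\theta_s,\qquad\phi_i(x)=\langle p_i,x\rangle
\]
is a critical point of $\F^s$. Indeed, $\Delta_g\phi=-s\lambda\phi$, $\sum w_i\,d\phi_i\otimes d\phi_i=\theta_sg_0$ and $|\phi|^2=\theta_s$. We follow this branch up to $s=2$.

\begin{dfn}
A \emph{frame} is a tuple $p=(p_1,\dots,p_r)$ in $\R^{n+1}$ with $\sum w_i\,p_i\otimes p_i=\theta I$ and, in the Einstein case, $\sum w_ip_i=0$. It defines the critical point
\[
z_p=\big(g_0,\,-\theta,\,(\langle p_i,\cdot\rangle)_i\big)
\]
of $\F_0$. We denote the set of all $z_p$ by $Z$.
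\end{dfn}

Frames correspond to linear isometric embeddings $\R^{n+1}\to E$, so $Z$ is a compact Stiefel manifold. The group $O(n+1)$ acts freely on it, and the quotient is the Grassmannian of $(n+1)$-planes in $E$. If $\dim E>n+1$, the critical points thus remain degenerate after dividing out the diffeomorphisms, for all $s>s_*$. We now show that at $s=2$ there is no further degeneracy.

Fix a frame $p$. For the rest of this section $\phi_i=\langle p_i,\cdot\rangle$, all operators refer to $g_0$, and vector fields are identified with $1$-forms. For $\dot z=(h,\eta,\psi)$ put
\[
\beta=\beta(\dot z)=\dv h-\tfrac12d\tr h+d\eta=\dv h-d\sigma .
\]
We shall need the Lichnerowicz Laplacian $\Delta_Lh=\nabla^*\nabla h+2nh-2(\tr h)g_0$ and the cubic forms
\[
T=\sum_iw_i\langle p_i,\cdot\rangle^3,\qquad\hat T=\frac n{3\theta}T .
\]
The linearization of $2(\Ric+\nabla^2f)$ is $\Delta_Lh+\Lie_\beta g_0$. Using $\nabla^2\phi_i=-\phi_ig_0$, we find that the derivative of \eqref{system} at $(z,\eps)=(z_p,0)$ in the direction $(\dot z,t)$ is
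\begin{align}
\Delta_Lh-nh+\Lie_\beta g_0&=2\textstyle\sum_iw_i(d\phi_i\otimes d\psi_i+d\psi_i\otimes d\phi_i),\label{L1}\\
(\Delta+n)\psi_i+(\tr h)\phi_i-\langle\beta,d\phi_i\rangle&=tn\phi_i^2,\label{L2}\\
(\Delta+n)\eta+2n\langle\phi,\psi\rangle&=2t\theta\hat T.\label{L3}
\end{align}

For every vector field $X$, the Lie derivative $\Lie_Xz_p=(\Lie_Xg_0,0,(\langle p_i,X\rangle)_i)$ solves this system with $t=0$. Given a smooth solution $\dot z$, let $X$ be the tangential part of $\theta^{-1}\sum w_i\psi_ip_i$. After subtracting $\Lie_Xz_p$ we have
\begin{equation}\label{normalization}
\textstyle\sum_iw_i\psi_i(x)\,p_i=\theta\rho(x)\,x
\end{equation}
for some function $\rho$. Then \eqref{L1} and \eqref{L3} become
\begin{equation}\label{M1}
\Delta_Lh-nh+\Lie_\beta g_0=2(n-2)\rho g_0,\qquad(\Delta+n)\eta=2\theta(t\hat T-n\rho).
\end{equation}
Multiply \eqref{L2} by $\theta^{-1}w_ip_i$ and sum over $i$. With $D$ the Euclidean gradient, this gives
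\begin{equation}\label{M2}
(\Delta+n)(\rho x)+(\tr h)x-\beta=tD\hat T .
\end{equation}
Now $(\Delta+n)(\rho x)=(\Delta\rho)x+2\nabla\rho$ and $D\hat T=3\hat Tx+\nabla\hat T$. The tangential and radial parts of \eqref{M2} are therefore
\begin{equation}\label{M3}
\beta=d(2\rho-t\hat T),\qquad\tr h=3t\hat T-\Delta\rho .
\end{equation}
Inserting these in the trace of the first equation of \eqref{M1}, we arrive at the scalar equation
\begin{equation}\label{M4}
\chi(-\Delta)\rho=t(5\Delta+3n)\hat T,\qquad\chi(a)=a^2-(n+4)a-2n(n-2).
\end{equation}

\begin{prop}\label{prop:kernel}
The operator $\chi(-\Delta)$ is invertible. Every smooth solution of \eqref{L1}--\eqref{L3} with $t=0$ and with $\psi$ taking values in $E$ is the sum of a Lie derivative $\Lie_Xz_p$ and a vector tangent to $Z$.
\end{prop}

\begin{proof}
The eigenvalues of $-\Delta$ are $0,n,2n+2,\dots$, and
\[
\chi(0)=-2n(n-2),\qquad\chi(n)=-2n^2,\qquad\chi(2n+2)=2(n-2)>0 .
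\]
Since $\chi$ increases on $[2n+2,\infty)$, the first claim follows.

Let $t=0$ and normalize as in \eqref{normalization}. Then $\rho=0$ by \eqref{M4}, so $\beta=0$ and $\tr h=0$ by \eqref{M3}. The first equation of \eqref{M1} reads $\nabla^*\nabla h+nh=0$, whence $h=0$. Then $d\eta=\beta=0$, and the second equation of \eqref{M1} gives $\eta=0$. By \eqref{L2}, $\psi_i=\langle\dot p_i,\cdot\rangle$ for some vectors $\dot p_i$. By \eqref{normalization}, $\sum w_i\,p_i\otimes\dot p_i=0$. In the Einstein case we also have $\sum w_i\dot p_i=0$. Thus $\dot p$ is tangent to the manifold of frames.
\end{proof}

\section{Perturbation of degenerate manifolds of critical points}

In this section, $\mathcal X\subset\mathcal Y$ are the spaces of $C^{2,1/2}$ and $C^{0,1/2}$ sections of a Euclidean vector bundle over a closed Riemannian manifold. Let
\[
J_\eps=J_0+\eps J^{(1)}+\eps^2J^{(2)}+O(\eps^3)
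\]
be a smooth family of functionals on an open subset of $\mathcal X$, whose $L^2$-gradient is a smooth map into $\mathcal Y$. Let $Z$ be a closed manifold of smooth critical points of $J_0$. Assume that, for each $z\in Z$, the Hessian $H_z$ of $J_0$ is an elliptic differential operator of second order with kernel $T_zZ$. Let $G$ be a group of isometric bundle automorphisms preserving $J_\eps$ and $Z$.

\begin{thm}\label{thm:abstract}
For small $\eps$ there is a $G$-equivariant map $\xi_\eps:Z\to\mathcal X$, smooth in $(z,\eps)$ and with $\xi_0=0$, that has the following properties. Write $\Phi_\eps(z)=J_\eps(z+\xi_\eps(z))$.
\begin{itemize}
\item[(i)] If $z$ is a critical point of $\Phi_\eps$, then $z+\xi_\eps(z)$ is a critical point of $J_\eps$.
\item[(ii)] If a finite subgroup $\Gamma\subset G$ has a fixed point in $Z$, then $J_\eps$ has a $\Gamma$-invariant critical point of this form.
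\item[(iii)] Suppose that $J^{(1)}$ vanishes on $Z$. Then $\eps^{-2}(\Phi_\eps-\Phi_0)$ extends smoothly to $\eps=0$, with value
\[
U(z)=J^{(2)}(z)+\tfrac12\,dJ^{(1)}(z)\dot z,\qquad\text{where}\quad H_z\dot z+\nabla J^{(1)}(z)=0 .
\]
\end{itemize}
If the data depend smoothly on further parameters, so does $\xi_\eps$, and the range of $\eps$ is locally uniform in these parameters.
\end{thm}

\begin{rmk}
The reduction is classical; see \cite{ACE,AM}. Part (ii) can be read in terms of homological visibility. The fixed set $Z^\Gamma$ is a closed manifold, so it carries non-trivial homology and cannot be removed by a perturbation. Here this amounts to the existence of a maximum, and no non-degeneracy is required of $\Phi_\eps$.
\end{rmk}

\begin{proof}
Since $H_z$ is elliptic and formally self-adjoint, it is an isomorphism between the $L^2$-orthogonal complements of $T_zZ$ in $\mathcal X$ and in $\mathcal Y$. By the implicit function theorem and the compactness of $Z$, there is a unique small $\xi_\eps(z)\perp T_zZ$ such that
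\[
\zeta:=\nabla J_\eps(z+\xi_\eps(z))\in T_zZ .
\]
It is smooth in all variables, and it is equivariant by uniqueness. Since $d\xi_\eps=O(\eps)$, we have
\[
d\Phi_\eps(z)\zeta=\langle\zeta,\zeta+d\xi_\eps(z)\zeta\rangle\ge\tfrac12\|\zeta\|^2,
\]
which proves (i).

For (ii), take a maximum of $\Phi_\eps$ on $Z^\Gamma$. The gradient of the invariant function $\Phi_\eps$ at this point is fixed by $\Gamma$. It is thus tangent to $Z^\Gamma$, and so it vanishes.

For (iii), write $\xi_\eps(z)=\eps\dot z+O(\eps^2)$. Differentiating in $\eps$ shows that $H_z\dot z+\nabla J^{(1)}(z)\in T_zZ$. Both summands are orthogonal to $T_zZ$, so their sum is zero. Taylor's formula now gives
\[
\Phi_\eps-\Phi_0=\eps^2\big(J^{(2)}+dJ^{(1)}\dot z+\tfrac12\langle H_z\dot z,\dot z\rangle\big)+O(\eps^3)=\eps^2U+O(\eps^3).\qedhere
\]
\end{proof}

\section{Einstein metrics and solitons without Killing fields}

To apply Theorem~\ref{thm:abstract}, we remove the diffeomorphism invariance by the usual gauge-fixing term. The linear operator $\beta$ of Section~3 can be applied to a triple $z$ itself, and it vanishes on $Z$. Set
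\[
J_\eps(z)=\F_\eps(z)-\frac12\int|\beta(z)|^2 .
\]
By \eqref{potential} and \eqref{comparison}, in both cases
\begin{equation}\label{J1}
J^{(1)}(z)=-\frac{2n}3\int\sum_iw_i\phi_i^3\,d\mu .
\end{equation}
This functional is invariant under diffeomorphisms. It vanishes on $Z$, because the integrand is odd there.

\begin{prop}\label{prop:gauge}
The family $J_\eps$ satisfies the assumptions of Section~4 with $G=G_w$. Moreover:
\begin{itemize}
\item[(i)] If $H_{z_p}\dot z+t\nabla J^{(1)}(z_p)=0$, then $\dot z$ solves \eqref{L1}--\eqref{L3}. In the Einstein case this holds after adding the constant $t\theta$ to every $\psi_i$.
\item[(ii)] For small $\eps$, every critical point of $J_\eps$ close to $Z$ is a smooth critical point of $\F_\eps$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{variation}, the gradient of $J_\eps$ is a quasilinear operator of second order with smooth coefficients. Up to terms containing at most one derivative in total, the Hessian of $\F_0$ at $z_p$ is
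\[
\int\Big(-\tfrac12|\nabla h|^2+\langle\beta,\dv h\rangle+|d\sigma|^2-\langle\beta,d\sigma\rangle-2|d\psi|^2\Big).
\]
The two terms containing $\beta$ add up to $|\beta|^2$, which the gauge-fixing term cancels. In the variables $(h,\sigma,\psi)$, the principal symbol of $H_{z_p}$ is therefore diagonal and invertible.

Consider the self-adjoint operator $\mathcal DX=\beta(\Lie_Xz_p)=(2(n-1)-\Delta_H)X$, where $\Delta_H$ is the Hodge Laplacian. On exact forms, $\Delta_H$ has the eigenvalues $n,2n+2,\dots$, none of which equals $2(n-1)$. On coexact forms, the eigenspace of $2(n-1)$ consists of the Killing fields. So $\ker\mathcal D$ is the space of Killing fields. Integration by parts shows that the image of $\beta$ is orthogonal to this space. Hence it lies in the image of $\mathcal D$.

Let $H_{z_p}\dot z+t\nabla J^{(1)}(z_p)=0$. Then $\dot z$ is smooth, and we pair the equation with $\Lie_Xz_p$. By the invariance of $\F_0$ and $J^{(1)}$, only the gauge-fixing term contributes, so $\int\langle\beta(\dot z),\mathcal DX\rangle=0$ for all $X$. Thus $\beta(\dot z)=0$, and the gauge-fixing term drops out of the equation. By \eqref{variation} this proves (i) in the soliton case.

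In the Einstein case, \eqref{comparison} gives the same equations, with \eqref{L2} projected onto $\one^\perp$. Since $\sum w_i\phi_i^2=\theta$, the projection replaces its right-hand side by $tn(\phi_i^2-\theta)$. Adding $t\theta$ to every $\psi_i$ restores \eqref{L2} and leaves \eqref{L1} and \eqref{L3} unchanged. This proves (i).

Now let $\dot z\in\ker H_{z_p}$. By (i) and Proposition~\ref{prop:kernel}, $\dot z\in\Lie_Xz_p+T_{z_p}Z$ for some $X$. Since $\mathcal DX=\beta(\dot z)=0$, the field $X$ is Killing, and so $\dot z\in T_{z_p}Z$. The reverse inclusion is clear. All the assumptions of Section~4 are thus satisfied.

Finally, let $z$ be as in (ii). The Euler--Lagrange system of $J_\eps$ is elliptic at $z$, so $z$ is smooth. Choose $X$ with $\mathcal DX=\beta(z)$ and $\|X\|_{H^2}\le C\|\beta(z)\|_{L^2}$. The invariance of $\F_\eps$ gives
\[
0=-dJ_\eps(z)\Lie_Xz=\int\big\langle\beta(z),\,\mathcal DX+\beta(\Lie_X(z-z_p))\big\rangle
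\ge\big(1-C'\|z-z_p\|_{C^2}\big)\|\beta(z)\|_{L^2}^2 .
\]
Hence $\beta(z)=0$ and $d\F_\eps(z)=dJ_\eps(z)=0$.
\end{proof}

The weights enter as smooth parameters: locally in $w$, a smooth choice of orthonormal bases identifies the spaces $E$. Theorem~\ref{thm:abstract}(ii), together with Propositions~\ref{prop:gauge} and~\ref{prop:decoupling}, therefore gives the following.

\begin{thm}\label{thm:existence}
Let $\dim E\ge n+1$, let $w$ range over a compact set of positive weights, and let $\eps>0$ be small enough. If a finite subgroup $\Gamma\subset G_w$ fixes a frame, then \eqref{system} has a smooth $\Gamma$-invariant solution at $C^2$-distance $O(\eps)$ from some $z_p$. In the Einstein case this solution satisfies $F=0$.
\end{thm}

For these solutions $\phi$ is $C^1$-close to an embedding, hence injective. Moreover,
\begin{equation}\label{hessians}
\eps^{-1}\nabla^2e^{\eps\phi_i}=-\langle p_i,x\rangle g_0+O(\eps).
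\end{equation}
So Proposition~\ref{prop:holonomy} applies for small $\eps$, as long as the $p_i$ stay away from zero.

\begin{proof}[Proof of Theorem~\ref{thm_1}]
Rescale the $N_i$ to have Einstein constant $\lambda$. The weights lie in a compact set that depends only on $n$ and $K$, and $\eps\le m_0^{-1/2}$. Apply Theorem~\ref{thm:existence} with trivial $\Gamma$, in the soliton case if $r=n+1$ and in the Einstein case if $r=n+2$. By Proposition~\ref{prop:reduction} we obtain a solution of \eqref{soliton}, which is Einstein if $r=n+2$. Remark~\ref{rmk:killing} determines its Killing fields.

Since $\dim E=n+1$, every frame maps $\R^{n+1}$ onto $E$. Therefore
\[
\langle p_i,p_j\rangle=\theta\,\frac{\delta_{ij}}{w_i}\quad(r=n+1),\qquad
\langle p_i,p_j\rangle=\theta\Big(\frac{\delta_{ij}}{w_i}-1\Big)\quad(r=n+2).
\]
In particular the $p_i$ stay away from zero and from each other. Thus the holonomy is $SO(\dim M)$, and the $\phi_i$ are pairwise distinct.

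If $r=n+1$, then $\eps F=\langle\sum w_ip_i,x\rangle+O(\eps)$ and $|\sum w_ip_i|^2=\theta$. Hence $F$ is not constant. If $\hat g$ were Einstein, the trace of \eqref{soliton} would make $\Delta_{\hat g}F$ constant, and then $F$ would be constant. So $\hat g$ is not Einstein.
\end{proof}

We next provide fibers without symmetry.

\begin{prop}\label{prop:fibers}
In every dimension $4k$, $k\ge1$, there are infinitely many pairwise non-isometric closed simply connected K\"ahler manifolds with $\Ric=\lambda g$, trivial isometry group and vanishing odd Betti numbers.
\end{prop}

\begin{proof}
Every smooth cubic surface has a positive K\"ahler--Einstein metric \cite{Tian}. It is simply connected with $b_2=7$, so it is not a product of lower-dimensional manifolds, and the metric is irreducible. Since the metric is not Ricci-flat, its only parallel complex structures are $\pm J$. An isometry between two such surfaces is therefore holomorphic or antiholomorphic.

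A general cubic surface has no non-trivial automorphism \cite{MM}. Complex conjugation acts antiholomorphically on the four-dimensional moduli space, so its fixed set is nowhere dense. We thus find infinitely many pairwise non-isometric cubic surfaces with trivial isometry group. By the uniqueness of the de~Rham decomposition, products of $k$ distinct ones have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_3}]
Einstein metrics are real-analytic \cite[Ch.~5]{Besse}. On a simply connected analytic Riemannian manifold, germs of Killing fields extend globally \cite{Nomizu}. So it suffices that the universal cover has no Killing field. For the trivial group, use Theorem~\ref{thm_1} and Proposition~\ref{prop:fibers}.

Let $\Gamma\subset O(n+1)$ be non-trivial and act freely on $S^n$. Passing to a multiple of the representation, we may assume $n\ge3$. Take the index set $\Gamma\times\{1,\dots,n+1\}$ with equal weights, and put
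\[
p_{(\gamma,j)}=\sqrt{(n+1)\theta}\;\gamma\mathbf e_j,
\]
where $(\mathbf e_j)$ is the standard basis. Since $\Gamma$ fixes no non-zero vector, $\sum_\gamma\gamma=0$, and $p$ is a frame for the Einstein case. It is fixed by $\Gamma$, which acts on the indices by left multiplication.

Let all fibers be the same manifold from Proposition~\ref{prop:fibers}, of large dimension. Theorem~\ref{thm:existence} gives an Einstein metric on $M$ for which $\Gamma$ acts freely by isometries. By Remark~\ref{rmk:killing} it has no Killing field, and $M/\Gamma$ is the required manifold.
\end{proof}

\section{Einstein metrics with prescribed isometry group}

To prove Theorem~\ref{thm_2} we need to know which frames survive the perturbation. We work in the Einstein case. We first compute the function $U$ of Theorem~\ref{thm:abstract}(iii), and then construct critical points of $U$ that encode a given graph.

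\subsection{The reduced function}

\begin{prop}\label{prop:U}
Up to an additive constant,
\begin{equation}\label{U}
U(z_p)=\alpha\sum_iw_i|p_i|^4+Q(T),\qquad\alpha=\frac{2n(n-2)}{(n+1)(n+2)(n+3)} .
\end{equation}
Here $Q$ is an $O(n+1)$-invariant quadratic form on the space of cubic forms, which depends only on $n$. For harmonic $T$,
\[
Q(T)=-\frac{n^2c_n}{9\theta}\int T^2,\qquad\text{where }c_n\to2\text{ as }n\to\infty .
\]
\end{prop}

\begin{proof}
The additional term in \eqref{comparison} is constant on $Z$. The shift of $\psi$ in Proposition~\ref{prop:gauge}(i) changes $dJ^{(1)}\dot z$ by a constant, and subtracting a Lie derivative does not change it. By \eqref{potential} and \eqref{J1} we thus have, up to a constant,
\[
U=\frac n3\int\sum_iw_i\phi_i^4-\frac n3\int\Big(3\sum_iw_i\phi_i^2\psi_i+T\sigma\Big),
\]
where $(h,\eta,\psi)$ solves \eqref{L1}--\eqref{normalization} with $t=1$.

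Let $\mathcal G$ be the inverse of $\Delta+n$ on even functions. By \eqref{L2} and \eqref{M2},
\[
\psi_i=n\,\mathcal G(\phi_i^2)+\langle p_i,\rho x-\mathcal GD\hat T\rangle
\]
up to a linear function, which is orthogonal to $\phi_i^2$. Since $3\sum w_i\phi_i^2p_i=DT$, we get
\begin{equation}\label{U2}
U=\sum_iw_i\int\Big(\frac n3\phi_i^4-n^2\phi_i^2\,\mathcal G(\phi_i^2)\Big)
-\frac n3\int\big(3\rho T-\langle DT,\mathcal GD\hat T\rangle+\sigma T\big).
\end{equation}

Consider the first term. If $|p_i|=1$, then $\int\phi_i^4=\frac3{(n+1)(n+3)}$. The function $\phi_i^2$ is the sum of the constant $\frac1{n+1}$ and a harmonic of degree two with squared norm $\frac{2n}{(n+1)^2(n+3)}$. On these two parts $\mathcal G$ acts as $\frac1n$ and $-\frac1{n+2}$. The integral is therefore
\[
\frac n{(n+1)(n+3)}-\fr\!ac{}{}\!
\]
\vspace{-2.2em}
\[
\frac n{(n+1)(n+3)}-\frac n{(n+1)^2}+\frac{2n^3}{(n+1)^2(n+2)(n+3)}=\alpha .
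\]

Consider now the second term. Equations \eqref{M4} and \eqref{M3} express $\rho$, $\beta$ and $\tr h$ in terms of $T$. The trace-free part of $h$ is obtained from \eqref{M1} by inverting $\nabla^*\nabla+n$. Then $\Delta\sigma=\dv(\dv h-\beta)$ determines $\sigma$ up to a constant, which is irrelevant because $\int T=0$. All these operations are linear and equivariant, and they depend only on $n$. Hence the second term of \eqref{U2} is a quadratic form $Q(T)$ as claimed.

If $T$ is harmonic, then $-\Delta T=3(n+2)T$ on the sphere, and \eqref{M4} gives
\[
\rho=\varrho\,\hat T,\qquad\varrho=-\frac{3(2n+5)}{2n^2+11n+6}.
\]
By \eqref{M3} and \eqref{M1},
\[
\tr h=3\big(1+(n+2)\varrho\big)\hat T,\qquad\eta=\frac{\theta(n\varrho-1)}{n+3}\,\hat T,
\]
the latter up to a linear function, which is orthogonal to $T$. The components of $DT$ are harmonics of degree two, and $\int|DT|^2=3(n+5)\int T^2$. Thus $Q(T)=-\frac n3c_n\int T\hat T$ with
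\[
c_n=3\varrho+\frac{3(n+5)}{n+2}+\frac32\big(1+(n+2)\varrho\big)-\frac{\theta(n\varrho-1)}{n+3}.
\]
Since $n\varrho\to-3$, the four terms tend to $0$, $3$, $-3$ and $2$.
\end{proof}

\subsection{Frames associated with a graph}

Put $q=n+2$. Let $v_1,\dots,v_q\in\R^{n+1}$ be the vertices of a regular simplex centered at the origin, with $|v_i|^2=\ell^2:=(n+1)\theta$. Then $\frac1q\sum v_i\otimes v_i=\theta I$. The symmetric group $\mathfrak S_q$ acts on $\R^{n+1}$ by permuting the $v_i$, and this representation is absolutely irreducible.

Consider a simple graph with vertices $1,\dots,q$ and edge set $\mathsf E$. We use the vertices and the edges together as the index set. For small $\delta>0$, let $w^\delta$ give weight $\delta$ to each edge and weight $\nu/q$ to each vertex, where $\nu=1-\delta|\mathsf E|$.

\begin{prop}\label{prop:graph}
For every sufficiently large $n$ there is $\tau>0$ with the following property. For each such graph and all small $\delta>0$, the function $U$ with weights $w^\delta$ has a non-degenerate critical point $[p^\delta]\in Z/O(n+1)$. It is fixed by the automorphisms of the graph, and as $\delta\to0$,
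\[
p^\delta_i\to v_i,\qquad p^\delta_{\{i,j\}}\to\tau(v_i+v_j).
\]
\end{prop}

\begin{proof}
We first choose coordinates. For $b=(b_e)_{e\in\mathsf E}$ in a fixed large ball of $(\R^{n+1})^{\mathsf E}$, set $p_e=b_e$ and $p_i=Av_i+a$. Here the vector $a$ and the positive symmetric matrix $A$ are determined by the frame conditions
\[
\nu a=-\delta\sum_eb_e,\qquad\nu(\theta A^2+a\otimes a)=\theta I-\delta\sum_eb_e\otimes b_e .
\]
Any $q$ points are the image of the simplex under a unique affine map. By polar decomposition, $b$ is therefore a chart of $Z/O(n+1)$ for small $\delta>0$.

The right-hand side of \eqref{U} is smooth in $(b,\delta)$ up to $\delta=0$. There $(A,a)=(I,0)$ and
\[
T=T_0:=\frac1q\sum_i\langle v_i,\cdot\rangle^3,
\]
so its value $U_0$ at $\delta=0$ does not depend on $b$. To compute its derivative in $\delta$, consider
\[
\Theta(A,a)=\frac\alpha q\sum_i|Av_i+a|^4+Q\Big(\frac1q\sum_i\langle Av_i+a,\cdot\rangle^3\Big).
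\]
The differential of $\Theta$ at $(I,0)$ is $\mathfrak S_q$-invariant, so it is a multiple of $\tr\dot A$. Scaling shows that it equals $\big(4\alpha\ell^4+6Q(T_0)\big)\tr\dot A/(n+1)$. At $\delta=0$ we have $\tr\partial_\delta A=\mathrm{const}-\frac1{2\theta}\sum|b_e|^2$. Writing $Q(\cdot,\cdot)$ for the polarization of $Q$, we conclude that
\begin{gather*}
\partial_\delta U|_{\delta=0}=\mathrm{const}+\sum_e\mathcal U(b_e),\\
\mathcal U(y)=\alpha|y|^4+2Q\big(T_0,\langle y,\cdot\rangle^3\big)-\big(2\alpha\ell^4+3Q(T_0)\big)\frac{|y|^2}{\ell^2}.
\end{gather*}

The $\mathfrak S_q$-invariant cubic forms are the multiples of $T_0$. Averaging over $y=v_1,\dots,v_q$ determines the multiple, and gives
\[
Q(T_0,\langle y,\cdot\rangle^3)=Q(T_0)\,\frac{T_0(y)}{T_0(v_1)},\qquad T_0(v_1)=\frac{n\theta\ell^4}{n+1}.
\]
The form $T_0$ is harmonic, because $\sum v_i=0$. For every harmonic cubic form $T$ one has
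\[
\int T\,\langle y,\cdot\rangle^3=\frac{6\,T(y)}{(n+1)(n+3)(n+5)} .
\]
We apply this to $\int T_0^2=\int T_0\langle v_1,\cdot\rangle^3$. Proposition~\ref{prop:U} then yields
\[
\kappa:=-\frac{Q(T_0)}{\alpha\ell^4}=\frac{n^2(n+2)\,c_n}{3(n-2)(n+1)(n+5)}\longrightarrow\frac23\qquad(n\to\infty).
\]

Identify $\R^{n+1}$ with the hyperplane $\{\sum y_i=0\}$ of standard Euclidean $\R^q$, through the similarity $v_i\mapsto\mathbf e_i-\frac1q\one$. Then $\mathcal U$ is a positive multiple of
\[
\frac14|y|^4-\frac B3\sum_iy_i^3+\frac C2|y|^2,\qquad
B=\frac{3\kappa(q-1)}{2(q-2)}\to1,\qquad C=\frac{(3\kappa-2)(q-1)}{2q}\to0 .
\]
For $\tau\ne0$, the point $y=\tau(\mathbf e_i+\mathbf e_j-\frac2q\one)$ is critical if and only if
\[
2\Big(1-\frac2q\Big)\tau^2-B\Big(1-\frac4q\Big)\tau+C=0 .
\]
For large $n$ this equation has a simple root $\tau$ close to $\frac12$. The Hessian at the corresponding point has the following eigenvalues:
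\begin{itemize}
\item $-B\tau$ on $\mathbf e_i-\mathbf e_j$;
\item $B\tau$ on the $(q-3)$-dimensional space of vectors whose $i$-th and $j$-th entries vanish;
\item a non-zero eigenvalue on $y$, because the root is simple.
\end{itemize}

So $b_{\{i,j\}}=\tau(v_i+v_j)$ is a non-degenerate critical point of $\sum_e\mathcal U(b_e)$. The implicit function theorem, applied to the gradient of $(U-U_0)/\delta$, continues it to small $\delta>0$. The invariance under the automorphisms of the graph follows from uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_2}}

(a) By Frucht's theorem \cite{Frucht}, $\Gamma$ is the automorphism group of a finite simple graph. Fix $n_0\ge4$, larger than the number of its vertices, such that Proposition~\ref{prop:graph} holds for all $n\ge n_0$. Given $d$, choose $n\in\{n_0,\dots,n_0+3\}$ so that $m=d-n$ is divisible by $4$. Since only four values of $n$ occur, we may regard $n$ as fixed. Add isolated vertices, on which $\Gamma$ acts trivially, until the graph has $q=n+2$ vertices.

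The points $v_i$ and $\tau(v_i+v_j)$ are non-zero and pairwise distinct. The distance $|v_k-\tau(v_i+v_j)|$ takes two values, and it takes the smaller one exactly when $k\in\{i,j\}$. Fix $\delta$ so small that the points of $p^\delta$ are still non-zero and distinct, and that their distances still detect incidence.

Assign the dimension $4\lfloor mw^\delta_i/4\rfloor$ to each index $i$, except for one added vertex, which receives the remainder of $m$. The resulting weights $w$ are $\Gamma$-invariant and tend to $w^\delta$ as $d\to\infty$. From Proposition~\ref{prop:fibers} choose pairwise non-isometric fibers of these dimensions: one for all the original vertices, one for all the edges, and one for each added vertex.

The function $\eps^{-2}(\Phi_\eps-\Phi_0)$ descends to $Z/O(n+1)$ and is smooth in $(\eps,w)$. At $(0,w^\delta)$ it has the non-degenerate critical point $[p^\delta]$. For large $d$ it therefore has a unique critical point $[p]$ nearby, which is fixed by $\Gamma$. As $\Phi_0$ is locally constant, $z_p$ is a critical point of $\Phi_\eps$.

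By Theorem~\ref{thm:abstract}(i) and Propositions~\ref{prop:gauge}, \ref{prop:decoupling} and~\ref{prop:reduction}, we obtain a positive Einstein metric $\hat g$ on the closed simply connected $d$-manifold $M$. Its holonomy is $SO(d)$ by \eqref{hessians} and Proposition~\ref{prop:holonomy}.

It remains to determine the isometry group. The fibers are K\"ahler and have no non-trivial isometries. So Proposition~\ref{prop:isometries} gives an injective homomorphism $\Psi\mapsto\pi$ from $\Isom(\hat g)$ to the permutations of the indices. Each such $\pi$ preserves the isometry types of the fibers. Hence it fixes the added vertices, and it maps original vertices to original vertices and edges to edges. It also preserves the numbers
\[
\max_{S^n}|\phi_k-\phi_e|=|p_k-p_e|+O(\eps),
\]
and thus the incidence relation. Therefore $\pi\in\Gamma$.

Conversely, let $\pi\in\Gamma$. Since $\pi$ fixes $[p]$, some $(R,\pi)\in G_w$ fixes $z_p$. By equivariance it fixes $z_p+\xi_\eps(z_p)$, and so it acts as an isometry of $\hat g$. Hence $\Isom(\hat g)\cong\Gamma$.

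\smallskip
(b) Apply Theorem~\ref{thm_1} with $n=3$, $r=4$ and $K=2$. Let $N_2,N_3,N_4$ be pairwise non-isometric manifolds of dimension $4\lfloor d/16\rfloor$ from Proposition~\ref{prop:fibers}. Let $N_1$ be the manifold from (a) of dimension $d-3-12\lfloor d/16\rfloor$.

The manifold $N_1$ is diffeomorphic to a product of cubic surfaces and a sphere of dimension at least $4$. Thus $b_3(N)=0$, and Proposition~\ref{prop:isometries} applies to every isometry of the resulting soliton. Since $N_1$ is not K\"ahler, no two fibers are isometric. The isometry group is therefore $\prod_i\Isom(N_i)\cong\Gamma$. \qed

\end{document}
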